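# Large normally hyperbolic cylinders and Arnold diffusion without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bernard proved that a highly differentiable perturbation of a convex integrable Hamiltonian has, near a partially Diophantine resonant torus, a normally hyperbolic cylinder whose size is independent of the size of the perturbation. We prove this for $C^2$ Hamiltonians, without convexity or a Diophantine condition, along resonances of any dimension. Under a twist condition and a homoclinic condition, we show that generic $C^3$ perturbations have orbits drifting along such cylinders. As a consequence, the Arnold diffusion theorem of Bernard, Kaloshin and Zhang holds for every integrable Hamiltonian whose Hessian determinant is not identically zero.

## 1. Introduction

Let $\mathcal P\subset\mathbb R^n$ be compact and convex, with nonempty interior. We study
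$$H=h(p)-\varepsilon^2G(t,q,p),\qquad (t,q,p)\in\mathbb T\times\mathbb T^n\times\mathcal P .$$
All orbits considered lie over the interior of $\mathcal P$. Write $q=(\theta,x)\in\mathbb T^m\times\mathbb T^r$ and $p=(I,J)$, where $m,r\ge1$. We work near the resonance $\partial_Jh=0$.

### Previous results

Bernard [B] assumes that $\partial^2h>0$, that $H$ has many derivatives, and that the averaged potential has a nondegenerate maximum. He constructs a $C^1$ normally hyperbolic cylinder over an $\varepsilon$-independent ball around an action $I$ with Diophantine frequency.

Bernard, Kaloshin and Zhang [BKZ] treat convex $C^4$ systems with $m=1$. They construct cylinders over arcs avoiding finitely many additional resonances. They deduce that cusp-generic perturbations have orbits whose actions drift by an amount independent of $\varepsilon$.

For convex $h$, cylinders and diffusion have also been obtained near and across strong resonances. See Kaloshin–Zhang [KZ], Cheng [C], Marco [Mar], Gidea–Marco [GM] and, in higher dimension, Cheng–Xue [CX].

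Less is known without convexity. Bounemoura–Kaloshin [BK] treat a special class of non-convex $h$. Gelfreich–Turaev [GT] prove generic drift assuming a transverse homoclinic cylinder, and note that their result does not directly apply to nearly integrable systems. Fayad–Paradela–Saprykina–Seara [FPSS] obtain drift for specially constructed analytic perturbations. I know of no earlier generic diffusion theorem for an arbitrary nondegenerate $h$.

### New results

Fix a reference perturbation $G_0$ and put $V(x,p)=\int G_0\,dt\,d\theta$. We assume:

**(H)** On an open set $\mathcal D\subset\mathbb R^m$ there are continuous maps $p_*(I)=(I,J_*(I))\in\operatorname{int}\mathcal P$ and $x_*(I)$ with $\partial_Jh(p_*)=0$ and $\partial_xV(x_*,p_*)=0$. With
$$B(I)=\partial_J^2h(p_*),\qquad A(I)=\partial_x^2V(x_*,p_*),$$
the matrix $BA$ has no eigenvalue in $(-\infty,0]$.

The spectral condition says exactly that $(x_*(I),0)$ is a hyperbolic equilibrium of the *slow system*
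$$F_I(x,y)=\tfrac12B(I)y\cdot y-V(x,p_*(I)).$$
It holds in Bernard's setting, where $A,B>0$. Put $\omega(I)=\partial_Ih(p_*(I))$. If $h,G_0\in C^k$, then $J_*,x_*,\omega$ are $C^{k-1}$. For a compact set $\mathcal C\subset\mathcal D$, let
$$\mathcal C_{N,\varepsilon}=\{I\in\mathcal C:\ |l+j\cdot\omega(I)|\ge N\varepsilon\ \text{ for all } l\in\mathbb Z,\ j\in\mathbb Z^m,\ 0<|j|\le N\}.$$

**Theorem A.** *Let $2\le k<\infty$, let $h,G_0\in C^k$ satisfy (H), let $\mathcal C\subset\mathcal D$ be compact, and let $\kappa>0$. There are $N,C,\varepsilon_0>0$, $c\in(0,\kappa)$ and a $C^k$-neighbourhood $\mathcal U$ of $G_0$ with the following property. For $G\in\mathcal U$ and $0<\varepsilon<\varepsilon_0$, the vector field of $H$ is tangent to a $C^{k-1}$ cylinder*
$$\big(x-x_*(I),\ (J-J_*(I))/\varepsilon\big)=\Xi(t,\theta,I),$$
*defined for $(t,\theta)\in\mathbb T^{1+m}$ and $I$ in a neighbourhood of $\mathcal C_{N,\varepsilon}$. Moreover:*

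1. *$|\Xi|\le c/2$, $\ |\partial_{(t,\theta)}\Xi|+\varepsilon|\partial_I\Xi|\le\kappa$, and $|\partial_\theta^i\partial_I^j\Xi|\le C\varepsilon^{-j}$ for $i+j\le k-1$.*
2. *The cylinder is part of a compact normally hyperbolic invariant manifold, with boundary, of a Hamiltonian that equals $H$ near the cylinder. Its slices $t=\mathrm{const}$ are symplectic.*
3. *It contains every full orbit of $H$ that stays in $\{I\in\mathcal C_{N,\varepsilon},\ |x-x_*(I)|\le c,\ |J-J_*(I)|\le c\}$.*

If $I_0\in\operatorname{int}\mathcal C$ and $(1,\omega(I_0))$ has no resonance with $0<|j|\le N$, then $\mathcal C_{N,\varepsilon}$ contains a fixed ball around $I_0$ for small $\varepsilon$. This recovers Bernard's theorem. The isolating neighbourhood in item 3 has a width independent of $\varepsilon$, whereas in [B, BKZ] its width in $J$ is $O(\varepsilon)$.

Call a homoclinic orbit of $F_I$ *nondegenerate* if the tangent spaces of the stable and unstable manifolds along it meet only in the flow direction. This is automatic when $r=1$.

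**Theorem B.** *Let $m=1$ and $3\le k\le\infty$, and let $h,G_0\in C^k$ satisfy (H). Let $\mathcal C\subset\mathcal D$ be a compact interval. Suppose that, for every $I\in\mathcal C$, we have $\omega'(I)\neq0$ and the equilibrium $(x_*(I),0)$ has a nondegenerate homoclinic orbit.*

*Then there are $N,C,\varepsilon_0>0$ and a $C^3$-open neighbourhood $\mathcal U$ of $G_0$ with the following property. Let $0<\varepsilon<\varepsilon_0$ and $[I_1,I_2]\subset\mathcal C_{N,\varepsilon}$. For a $C^k$-open and dense set of $G\in\mathcal U\cap C^k$, some orbit of $H$ goes from $\{I<I_1\}$ to $\{I>I_2\}$ inside $\{|J-J_*(I)|<C\varepsilon\}$.*

**Theorem C.** *Let $n\ge2$, $3\le k\le\infty$ and $h\in C^k$, with $\det\partial^2h\not\equiv0$. There is a continuous function $\ell:C^k(\mathbb T\times\mathbb T^n\times\mathcal P)\to[0,1]$, positive on an open dense set, with the following property. For every $\varepsilon>0$ and every $G$ in an open dense subset of $\{\ell>\varepsilon\}$, the Hamiltonian $h-\varepsilon^2G$ has an orbit with*
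$$|p(t_1)-p(t_0)|>\ell(G)\quad\text{for some }t_0,t_1 .$$

Theorem C is the main theorem of [BKZ], with the same cusp-shaped genericity, but with convexity replaced by nondegeneracy at one point and $C^4$ replaced by $C^3$. We do not cross strong resonances, and we do not treat analytic genericity.

### Method and credit

We average the rescaled flow directly, so no normal form is needed and no derivatives are lost. The variational methods of [BKZ] need convexity. We replace them by a degree argument that does not require transverse homoclinic intersections in the full system.

Several ingredients come from earlier work:

- Scaling the fast angle is from [B].
- Invariant circles as the only obstruction to drift go back to Moeckel [Mo] and Le Calvez [L]; see also [GM].
- Combining recurrence with an inclination lemma follows [GT, GLS].
- The Hölder parametrization of invariant circles by area is from Cheng–Yan [CY]; see also [BKZ].

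Besides the fibre contraction theorem [HPS], we use three classical results.

**Birkhoff's theorem** ([Ma], [KH, §13.2]). Let $f$ be a $C^1$ twist diffeomorphism of a compact annulus, isotopic to the identity and preserving an area form. Let $U$ be an invariant open neighbourhood of the upper boundary, homeomorphic to a half-open annulus, whose closure misses the lower boundary. Then $U$ is the region above a Lipschitz graph. The Lipschitz constant is bounded in terms of the twist and $\|Df^{\pm1}\|$.

**Sard–Bates theorem** [Ba]. The critical values of a $C^{1,1}$ function on a surface have measure zero.

**Hamiltonian Kupka–Smale theorem** [R]. For a dense set of smooth time-periodic Hamiltonians, no periodic point of the time-one map has a root of unity as a multiplier, and the stable and unstable manifolds of hyperbolic periodic points are transverse.

## 2. Averaging and invariant graphs

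Throughout, $o(1)$ denotes a quantity that tends to zero uniformly as
$$\varepsilon+N^{-1}+\|G-G_0\|_{C^k}\to0 .$$

Fix a compact domain $\mathcal C'\subset\mathcal D$ with smooth boundary and with $\mathcal C$ in its interior. By mollifying an indicator function, choose $\chi(I)$ equal to $1$ within distance $\varepsilon$ of $\mathcal C_{N,\varepsilon}$, supported within distance $3\varepsilon$ of it, and satisfying $|D^j\chi|\le C_j\varepsilon^{-j}$. Put
$$\widehat H=h-\varepsilon^2\widehat G,\qquad \widehat G=V+\chi(I)(G-V).$$
Let $\varphi^t$ be the flow of $\widehat H$ on $(t,q,p)$-space. It conserves $I$ outside $\operatorname{supp}\chi$, so $\{I\in\mathcal C'\}$ is invariant. Set
$$u=I/\varepsilon,\qquad \xi=x-x_*(I),\qquad y=(J-J_*(I))/\varepsilon .$$

Given a base point $(t_0,\theta_0,I_0)$ with $I_0\in\mathcal C'$, put
$$\tau=\varepsilon(t-t_0),\qquad \tilde\theta=\theta-\theta_0-(t-t_0)\omega(I_0),\qquad \tilde u=u-I_0/\varepsilon .$$
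The *model* at this point is the system
$$\frac{d}{d\tau}\big(\tilde\theta+J_*'(I_0)^{T}x\big)=\omega'(I_0)\tilde u,\qquad \frac{d\tilde u}{d\tau}=0,\qquad (x,y)\text{ follows }F_{I_0}.\tag{1}$$

**Lemma 1.** *Fix $R_0>0$. For $|\tau|\le R_0$, the flow of $\widehat H$ in the variables $(\tilde\theta,\tilde u,x,y)$ is $o(1)$-close in $C^{k-1}$ to the model flow on $\{|\tilde u|,|y|\le R_0\}$, uniformly in the base point.*

*Proof.* It suffices to consider sequences with $\varepsilon\to0$, $N\to\infty$, $G\to G_0$ and $I_0$ convergent. Write $p=p_0+\varepsilon v$, where $p_0=p_*(I_0)$. In the time $\tau$, the motion has Hamiltonian
$$\frac{h(p_0+\varepsilon v)-h(p_0)-\varepsilon\,\partial h(p_0)v}{\varepsilon^2}-\widehat G\Big(t_0+\frac\tau\varepsilon,\ \theta_0+\frac{\tau\,\omega(I_0)}\varepsilon+\tilde\theta,\ x,\ p_0+\varepsilon v\Big).$$
Since $dv/d\tau$ is bounded, only a bounded set of $v$ matters. On that set, the spatial derivatives of order at most $k$ are bounded and equicontinuous, uniformly in $\tau$. Apart from the term $\chi\cdot(G_0-V)$, the Hamiltonian is $o(1)$-close in $C^k$ to
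$$\tfrac12\partial^2h(p_0)v\cdot v-V(x,p_0).\tag{2}$$

We claim that the integral of $\chi\cdot(G_0-V)$ over any bounded $\tau$-interval, at fixed $(\tilde\theta,x,v)$, tends to zero in $C^k$. If $\chi$ vanishes on the set considered, this is clear. Otherwise $I_0$ is within $O(\varepsilon)$ of $\mathcal C_{N,\varepsilon}$, so
$$|l+j\cdot\omega(I_0)|/\varepsilon\to\infty\qquad\text{for each fixed }(l,j)\ne0 .$$
Approximate $G_0-V$ in $C^k$ by a Fejér sum in $(t,\theta)$. This sum has zero mean, and each of its finitely many modes contributes $O(\varepsilon/|l+j\cdot\omega(I_0)|)$ to the integral. This proves the claim.

By Gronwall's inequality, the solutions and their derivatives of order at most $k-1$ in the initial condition are bounded and equi-Lipschitz in $\tau$. Take convergent initial conditions and a uniformly convergent subsequence. Freezing the solution on short time intervals and using the claim, we can pass to the limit in the integral form of the equations and of the variational equations. The limits solve the corresponding equations of (2), whose solutions are unique. This gives $C^{k-1}$ convergence.

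Finally, $v=(\tilde u,\,J_*'(I_0)\tilde u+y)+o(1)$ in $C^{k-1}$, and $J_*'=-B^{-1}\partial_I\partial_Jh$. This substitution turns the equations of (2) into (1). ∎

The next lemma is standard. We include a proof because we need uniform constants. Let $\Omega$ be the product of a flat torus and a compact smooth Euclidean domain, with its path metric. Let $\mathbb B$ be the closed unit ball of $\mathbb R^r$. Call $\Omega\times\mathbb B\times\mathbb B$ the *tube*. It has coordinates $(w,a,b)$, and we use the maximum of the three norms.

**Lemma 2.** *Let $\Phi$ and $\Phi^{-1}$ be $C^{k-1}$ on the tube and preserve the condition $w\in\Omega$. Suppose that*
$$\|D\Phi^{\pm1}-\operatorname{diag}(\mathrm{Id},\mathsf A(w)^{\pm1},\mathsf A(w)^{\mp1})\|\le\eta,\qquad \|D^j\Phi^{\pm1}\|\le\eta\quad(2\le j\le k-1),$$
*where $\|\mathsf A^{-1}\|\le\frac14$ and $\|\mathsf A\|\le C_1$. Suppose also that the $(a,b)$-components of $\Phi^{\pm1}(w,0,0)$ have norm at most $\eta_0\le\eta$. For small $\eta$ the following hold, with constants depending only on $k$, $C_1$ and the dimensions.*

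*(a) The points whose forward, backward, or full orbits stay in the tube form graphs*
$$W^+_{\rm loc}:\ a=\sigma^+(w,b),\qquad W^-_{\rm loc}:\ b=\sigma^-(w,a),\qquad \Lambda:\ (a,b)=\sigma(w),$$
*with $C^{k-1}$ norms $O(\eta)$. Also $|\sigma|=O(\eta_0)$, and $\Lambda$ is normally hyperbolic.*

*(b) If $k\ge3$, there are $C^1$ maps $\pi^\pm:W^\pm_{\rm loc}\to\Lambda$, characterized by*
$$\operatorname{dist}(\Phi^{\pm\nu}\zeta,\Phi^{\pm\nu}\pi^\pm\zeta)=O(3^{-\nu}).$$
*They are $O(\eta)$-close in $C^1$ to the projection to $w$.*

*(c) Let $k\ge3$, let $O$ be a neighbourhood of $\zeta\in W^+_{\rm loc}$, and let $z\in\Lambda$ be a limit point of the forward orbit of $\zeta$. Then the fibre $(\pi^-)^{-1}(z)$ is a graph over $a\in\mathbb B$. It is a uniform limit of continuous graphs whose points are reached from $O$ by forward iteration within the tube.*

*Proof.* (a) For a function $\varsigma(w,b)$ of $C^{k-1}$ norm at most $1$, define $a=\Gamma\varsigma(w,b)$ by the equation $\Phi_a=\varsigma(\Phi_w,\Phi_b)$. This has a unique solution, because
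$$a\mapsto a-\mathsf A^{-1}\big[\Phi_a-\varsigma(\Phi_w,\Phi_b)\big]$$
is an $O(\eta)$-Lipschitz map of $\mathbb B$ into itself. The operator $\Gamma$ contracts $C^0$ distances by a factor $\frac13$. Differentiating the equation gives
$$\|D^j\Gamma\varsigma\|\le\tfrac13\|D^j\varsigma\|+O(\eta),\qquad 0\le j\le k-1 .$$
With the lower derivatives fixed, the induced action on the $j$-th derivative is a contraction. By the fibre contraction theorem, $\Gamma^\nu0$ converges in $C^{k-1}$ to a function $\sigma^+$ of norm $O(\eta)$. The quantity $|a-\sigma^+|$ at least triples under iteration within the tube. Hence the graph of $\sigma^+$ is $W^+_{\rm loc}$.

The same argument for $\Phi^{-1}$ gives $\sigma^-$, and intersecting the graphs gives $\sigma$. Invariance implies $\|\sigma\|_\infty\le(\frac14+O(\eta))\|\sigma\|_\infty+\eta_0$.

The cones around the $a$- and $b$-directions are invariant under $D\Phi$ and $D\Phi^{-1}$ respectively, and their vectors are expanded by at least $3$. The map $f=\Phi|_\Lambda$ satisfies $\|Df^{\pm1}\|\le\mu:=1.1$. This gives normal hyperbolicity.

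(b) Use coordinates $(w,b)$ on $W^+_{\rm loc}$, recentred so that $\Lambda=\{b=0\}$. Write $\Phi^\nu=(w_\nu,b_\nu)$. By induction,
$$|b_\nu|\le C3^{-\nu},\quad |Dw_\nu|\le\mu^\nu,\quad |Db_\nu|\le C(\nu+1)(\mu/3)^\nu,\quad \|D^2f^{-\nu}\|\le C\nu\mu^{2\nu}.$$
The function $f^{-1}\circ w_1-w$ vanishes on $b=0$ and has $C^2$ norm $O(\eta)$. Therefore $\pi_\nu=f^{-\nu}\circ w_\nu$ satisfies
$$\|\pi_{\nu+1}-\pi_\nu\|_{C^1}\le C\eta(\nu+1)(\mu^3/3)^\nu .$$
The limit $\pi^+$ commutes with $\Phi$ and differs from $w$ by $O(|b|)$. This gives the stated rate. The rate characterizes $\pi^+$ because $\|Df^{-1}\|<3$. The proof for $\pi^-$ is symmetric.

(c) Iterate a small disc through $\zeta$ in the $a$-direction, discarding the points that leave the tube. By the cone estimates, for large $\nu$ the image contains an $O(\eta)$-Lipschitz graph over $\mathbb B$ through $\Phi^\nu\zeta$. A subsequence of these graphs converges to a graph through $z$. The backward orbits of its points stay in the tube and approach the orbit of $z$ at rate $3^{-\nu}$. So the limit graph lies in $(\pi^-)^{-1}(z)$. It is the whole fibre, since by (b) the map $\pi^-$ is injective for fixed $a$. ∎

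## 3. Proof of Theorem A

By (H), $BA$ has a real square root $R(I)$, continuous in $I$, with spectrum in the open right half-plane. In the linearized slow system, the variables $\xi\pm R^{-1}By$ evolve with the matrices $\pm R$.

Choose $\tau_0$ such that $\|e^{-\tau_0R}\|\le\frac14$ on $\mathcal C'$. Put $T=\lfloor\tau_0/\varepsilon\rfloor$ and $\Phi=\varphi^T$. Since $T$ is an integer, $\Phi$ preserves each slice $t=\mathrm{const}$. Let $M(I)$ be a smooth approximation of $R^{-1}B$, and use the coordinates
$$w=\delta^{-1}(\alpha\theta,u),\qquad a=\delta^{-1}(\xi+My),\qquad b=\delta^{-1}(\xi-My).$$

Given $\eta$, first choose $\alpha<1$ small and $M$ close to $R^{-1}B$. By (1), the derivative of the model map along $a=b=0$ is then within $\eta/3$ of $\operatorname{diag}(\mathrm{Id},e^{\tau_0R},e^{-\tau_0R})$. Next choose $\delta$ so small that this derivative varies by less than $\eta/3$ on the tube, and the higher derivatives are less than $\eta/3$. Make these choices for the inverse map as well.

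By Lemma 1, $\Phi$ now satisfies the hypotheses of Lemma 2 on each slice, with $\eta_0=o(1)$. We obtain graphs $\Lambda_t$ over $\mathbb T^m\times\mathcal C'$.

For $|s|\le1$, the map $\varphi^s$ commutes with $\Phi$ and changes $(a,b)$ by $o(1)$. Thus $\varphi^s\Lambda_t$ is a $\Phi$-invariant subset of the tube, and it lies in $\Lambda_{t+s}$. Consequently $\Lambda=\bigcup_t\Lambda_t$ is a flow-invariant graph. It is jointly $C^{k-1}$, because the flow is.

Lemma 2 gives $\Xi=o(1)$, $\partial_{(\theta,u)}\Xi=O(\eta)$, and bounded higher derivatives in $(\theta,u)$. Along orbits in $\Lambda$ we have $\dot\xi,\dot y,\dot u=O(\varepsilon)$ and $\dot\theta=O(1)$. Invariance therefore gives $\partial_t\Xi=O(\eta+\varepsilon)$. This proves item 1, for any fixed $c$.

On $\Lambda_t$ we have $\varepsilon^{-1}dp\wedge dq=du\wedge d\theta+O(\eta+\varepsilon)$, which is nondegenerate. Since $\widehat H=H$ when $I$ is within $\varepsilon$ of $\mathcal C_{N,\varepsilon}$, item 2 follows.

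Consider an orbit as in item 3, with $\varepsilon\le c$. It is also an orbit of $\widehat H$. Since $\dot p=O(\varepsilon^2)$,
$$\xi(t+\sqrt c/\varepsilon)-\xi(t)=\frac{\sqrt c}{\varepsilon}\,\partial_Jh(p(t))+O(c).$$
The left side is $O(c)$, so $\partial_Jh(p(t))=O(\sqrt c\,\varepsilon)$. Since $B$ is invertible and $|J-J_*|\le c$, this gives $y=O(\sqrt c)$. For $c$ small relative to $\delta$, the orbit stays in the tube, and so lies in $\Lambda$. ∎

## 4. The splitting function

In Sections 4–6 we assume the hypotheses of Theorem B. We use the construction above with $k=3$, taking for $\mathcal C'$ an interval on which $\omega'\ne0$.

### 4.1. Barriers and stable manifolds

In the coordinates $(\theta,u)$ on $\Lambda_t$, Lemma 1 gives
$$D\Phi^{\pm1}=\begin{pmatrix}1&\pm\tau_0\omega'(I)\\0&1\end{pmatrix}+O(\eta).$$
For small $\eta$, the restriction of $\Phi$ is therefore an area-preserving twist map. Birkhoff's theorem applies with a Lipschitz constant $L\ge1$ independent of $\varepsilon$, $t$ and $G$.

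A *barrier* is a flow-invariant torus $\mathcal T=\{u=\gamma(t,\theta)\}\subset\Lambda$ such that every $\gamma(t,\cdot)$ is $L$-Lipschitz. By invariance, barriers are also uniformly Lipschitz in $t$.

Extend $W^\pm_{\rm loc}$ and $\pi^\pm$ by iteration, in all slices, to the stable manifold $W^+$ and the unstable manifold $W^-$ of $\Lambda$. By their dynamical characterizations, $W^\pm$ are flow-invariant and $\pi^\pm$ commute with the flow. In particular they are $C^1$ jointly with $t$.

In Lemma 2, $\sigma^\pm$ and $\pi^\pm$ are limits, at uniform geometric rates, of expressions involving finitely many iterates. This has two consequences.

- For fixed $\varepsilon$, these maps depend continuously on $G$ in the $C^0$ topology.
- Near any base point with $I_0$ close to $\mathcal C$, they are $o(1)$-close in $C^1$, on each slice, to the corresponding maps of the model.

For the second point, Lemma 1 gives $C^0$ convergence of $\sigma^\pm$, and their $C^2$ bounds upgrade it to $C^1$ convergence. Each $\pi_\nu$ then converges in $C^1$, and the tails are uniformly small in $C^1$.

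In the model, $W^\pm$ are the products of the $(\theta,u)$-annulus with the slow stable and unstable manifolds. The projections $\pi^\pm$ preserve $u$ and $\theta+J_*'(I_0)\cdot x$, with $x$ lifted along orbits.

### 4.2. A section

Fix $\beta>0$, small compared with $1/L$. Let $I^0\in\mathcal C$. Choose a point $(x^0,y^0)$ with $y^0\ne0$ on a nondegenerate homoclinic orbit of $F_{I^0}$. Take linear coordinates $x-x^0=(x_1,x')$, with dual coordinates $(y_1,y')$, such that $(By^0)_1>0$.

Near this point, $(x',y')$ are symplectic coordinates on the intersection of $\{x_1=0\}$ with the slow energy level. The slow unstable and stable manifolds cut it in transverse Lagrangian submanifolds. Choose affine symplectic coordinates $(X,Y)$ in place of $(x',y')$, centred at the point, in which their tangent spaces are $Y=0$ and $Y=X$ respectively. If $r=1$, these variables are absent.

To have smooth coordinates, choose $\tilde J\in C^\infty$ with $\|\tilde J-J_*\|_{C^2}\le\varepsilon^2$. Near the section, put
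$$y=(J-\tilde J(I))/\varepsilon,\qquad \vartheta=\theta+\tilde J'(I)\cdot(x-x^0).$$
This changes $y$ by $o(1)$ in $C^1$, and $p\,dq-I\,d\vartheta-\varepsilon y\,dx$ is exact.

Let $\Sigma$ be the part of $\{x_1=0\}$ where $(I,x,y)$ is close to $(I^0,x^0,y^0)$. It is transverse to the flow, and $\partial_{y_1}\widehat H=\varepsilon\dot x_1>0$ on it. Thus $(t,\vartheta,u,X,Y,E)$, with $E=\widehat H$, are coordinates on $\Sigma$. The Poincaré–Cartan form $\varpi=p\,dq-\widehat H\,dt$ satisfies
$$\varpi|_\Sigma=\varepsilon u\,d\vartheta+\varepsilon Y\,dX-E\,dt+\text{an exact form}.\tag{3}$$

Fix $\nu_0$ such that the model iterates of the homoclinic point of order $\pm\nu$ lie in the interior of the tube for all $\nu\ge\nu_0$. Put
$$\mathcal W^\pm=\{\zeta\in\Sigma:\Phi^{\pm\nu_0}\zeta\in W^\pm_{\rm loc}\}.$$
By §4.1 and Lemma 1, the equations defining $\mathcal W^\pm$ on each slice are $o(1)$-close in $C^1$ to those of the model.

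Choose a small $\rho>0$, and then a small compact interval $\mathcal J$ around $I^0$. By the implicit function theorem, $\mathcal W^\pm$ are $C^1$ graphs
$$(Y,E)=(Y^\pm,E^\pm)(t,\vartheta,u,X)$$
over a neighbourhood of $\{(t,\vartheta)\in\mathbb T^2,\ \varepsilon u\in\mathcal J,\ |X|\le\rho\}$. Writing $d'$ for the differential in $(\vartheta,u,X)$, they satisfy
$$\begin{gathered}|Y^-|+|Y^+-X|\le\beta\rho,\qquad |d'Y^-|+|d'(Y^+-X)|\le\beta,\\ |d'((\theta,u)\circ\pi^\pm)-d'(\vartheta,u)|\le\beta,\qquad |u\circ\pi^\pm-u|\le\beta .\end{gathered}\tag{4}$$

The homoclinic orbit passes through $(x^0,y^0)$ only once. The orbits under consideration follow it for a bounded slow time and then stay close to $\Lambda$. Taking $\Sigma$ small, we therefore also have:

**(R)** $\Sigma$ is disjoint from $\Lambda$, and neither the past orbits of $\mathcal W^-$ nor the future orbits of $\mathcal W^+$ meet $\Sigma$ again.

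Cover $\mathcal C$ by the interiors of finitely many intervals $\mathcal J$. Fix $N$, $\varepsilon_0$ and $\mathcal U$ so that all the preceding statements hold for each of them.

From now on, $\varepsilon$ and $[I_1,I_2]$ are fixed. Call the intervals $\mathcal J\cap[I_1,I_2]$ *windows*. The oscillation of $I$ on a barrier is $O(\varepsilon)$. So, if $\varepsilon_0$ was chosen small, every barrier in $\{I_1\le I\le I_2\}$ lies over a single window.

### 4.3. The splitting and its potential

Fix a window. For $z\in\Lambda$ over it and $|X|\le\rho$, (4) gives a unique point
$$\zeta(z,X)=(t,\vartheta,u,X,Y,E)\in\mathcal W^-\quad\text{with}\quad\pi^-\zeta=z .$$
By (4) and the contraction principle, the equation $Y=Y^+(t,\vartheta,u,X)$ at this point has a unique solution $X=X(z)$. At this solution, define
$$\Delta(z)=E-E^+(t,\vartheta,u,X),\qquad S(z)=\pi^+(t,\vartheta,u,X).$$
Both maps are $C^1$. If $\Delta(z)=0$, then $\zeta$ is a homoclinic point, with past asymptotic point $z$ and future asymptotic point $S(z)$.

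Now let $\mathcal T$ be a barrier over the window. By (4), the condition $\pi^+(t,\vartheta,u,X)\in\mathcal T$ is equivalent to an equation $u=u^+(t,\vartheta,X)$. The function $u^+$ is Lipschitz, with constant $O(L)$ in $(\vartheta,X)$.

For $z\in\mathcal T$ and $\lambda\in[0,1]$, put $u_\lambda=\lambda u+(1-\lambda)u^+$ at the point $\zeta(z,X)$. Solve $Y=Y^+(t,\vartheta,u_\lambda,X)$ for $X$, again by contraction, and set
$$v_\lambda(z)=\big(E-E^+(t,\vartheta,u_\lambda,X),\ u-u^+(t,\vartheta,X)\big)\in\mathbb R^2 .$$
If the second component vanishes for one $\lambda$, then the same $X$ solves the equation for every $\lambda$. Hence **the zero set of $v_\lambda$ is independent of $\lambda$.**

At $\lambda=1$ we have $v_1=(\Delta,g)$, where $g$ is positive, zero or negative according as $S(z)$ lies above, on or below $\mathcal T$.

At $\lambda=0$, (4) shows that $z\mapsto(t,\vartheta)$ is a bi-Lipschitz homeomorphism $\mathcal T\to\mathbb T^2$. Indeed, it preserves $t$, and on each slice it has degree one and slope $1+O(\beta L)$. We use it to identify $\mathcal T$ with $\mathbb T^2$.

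**Lemma 3.** *There is a $C^{1,1}$ function $P_{\mathcal T}$ on $\mathbb T^2$, of mean zero, with*
$$v_0=(-\partial_tP_{\mathcal T},\ \varepsilon^{-1}\partial_\vartheta P_{\mathcal T}).$$

*Proof.* The construction at $\lambda=0$ gives Lipschitz maps $\zeta^\pm:\mathbb T^2\to\mathcal W^\pm$ with the same coordinates $(t,\vartheta,X,Y)$, and with $\pi^\pm\zeta^\pm\in\mathcal T$. By (3), it suffices to show that $\varpi$ has the same integral over $\zeta^-(\mathsf c)$ and $\zeta^+(\mathsf c)$ for every smooth loop $\mathsf c$ in $\mathbb T^2$.

Integrals of $\varpi$ over loops are invariant under the flow. The images of $\zeta^\pm(\mathsf c)$ and $\pi^\pm\zeta^\pm(\mathsf c)$ under $\Phi^{\pm\nu}$ have length $O(\mu^\nu)$ and are $O(3^{-\nu})$-close. By Stokes' theorem, letting $\nu\to\infty$, the integral over $\zeta^\pm(\mathsf c)$ equals the integral over $\pi^\pm\zeta^\pm(\mathsf c)$.

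The two projected loops are homotopic in phase space, and hence in $\mathcal T$. The form $d\varpi$ vanishes on the Lipschitz surface $\mathcal T$, because its tangent planes contain the flow direction. So the two integrals agree. ∎

We shall use two conditions, imposed on every window.

**(G1)** For every barrier $\mathcal T$ over the window, the set of maximum points of $P_{\mathcal T}$ misses some circle $\{t=\mathrm{const}\}$ and some circle $\{\vartheta=\mathrm{const}\}$.

**(G2)** The function $\Delta$ does not vanish identically on any nontrivial orbit segment of $\Lambda$ lying over the window.

## 5. Conditions (G1) and (G2) imply drift

Let $\mathcal N=\{I\in\mathcal C',\ |J-J_*(I)|<C\varepsilon\}$. Choose $C$, independently of $\varepsilon$, so that $\mathcal N$ contains the past orbits of each $\mathcal W^-$, the future orbits of each $\mathcal W^+$, and all orbit segments of duration $T$ starting in the tube.

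Let $O$ be the open set of points reached from $\{I<I_1\}$ by forward orbit segments of $\widehat H$ inside $\mathcal N$. Define
$$K^\circ=\{\pi^+\zeta:\ \zeta\in O\cap W^+,\text{ and the future orbit of }\zeta\text{ stays in }\mathcal N\},\qquad K=\overline{K^\circ}.$$
The set $K^\circ$ is forward invariant and contains $\Lambda\cap\{I<I_1\}$. It is open in $\Lambda$, since $\pi^+$ is a submersion. The flow on $\Lambda$ preserves the finite volume $dt\wedge d\varpi$. So $\varphi^tK^\circ$ has full measure in $K^\circ$ for $t\ge0$, and $K$ is invariant in both time directions.

**Lemma 4.** *Let $z(t)$, $t_1\le t\le t_2$, be an orbit segment in $K$ over a window, with $\Delta(z(t_1))\Delta(z(t_2))<0$. Then $S(z(t))\in K$ for some $t\in[t_1,t_2]$.*

*Proof.* If $z\in K^\circ$ is recurrent under $\Phi$, Lemma 2(c) shows that its local unstable fibre is a uniform limit of graphs contained in $O$. By Poincaré recurrence, such points are dense in $K$. By continuity of the fibres, the same conclusion holds for every $z\in K$.

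Consider the map $(t,X)\mapsto\zeta(z(t),X)$ on $Q=[t_1,t_2]\times\{|X|\le\rho\}$. Flow all its values back to time $t_1-\nu T$, with $\nu$ large. They then lie in a single local unstable fibre over a point of $K$. Replace each of them by the point with the same $a$-coordinate on an approximating graph in $O$, and flow forward to the corresponding crossing of $\Sigma$. This shows that our map is a uniform limit of continuous maps $\zeta_i:Q\to O\cap\Sigma$.

The map $\Theta=(E-E^+,\,Y-Y^+)$ on $\Sigma$ vanishes exactly on $\mathcal W^+$. The second component of $\Theta\circ\zeta$ is within $\beta\rho$ of $-X$, and vanishes only at $X=X(z(t))$. There the first component equals $\Delta(z(t))$. Interpolating linearly in the first component and then in the second, we deform $\Theta\circ\zeta$ to $(\Delta(z(t)),-X)$ without zeros on $\partial Q$. Its degree is therefore nonzero.

Thus $\Theta\circ\zeta_i$ has a zero for large $i$. This gives points of $O\cap\mathcal W^+$, whose projections under $\pi^+$ lie in $K^\circ$ and accumulate at some $S(z(t))$. ∎

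**Lemma 5.** *Assume (G1) and (G2). If $\mathcal T\subset K$ is a barrier over a window, then $K\cap\Lambda_0$ contains a connected set meeting both $\mathcal T$ and the region above $\mathcal T$.*

*Proof.* **Step 1: a disc of nonzero degree.** By (G1), the maximum set of $P_{\mathcal T}$ lies in an open square in $\mathbb T^2$. By Sard–Bates, there is a regular value so close to the maximum that its superlevel set is a compact subset of that square. The level set contains a $C^1$ Jordan curve, which bounds a closed disc $\mathbb D$ in the square.

The gradient is normal to this curve, so it has winding number $\pm1$ along it. By Lemma 3 and the homotopy $v_\lambda$, the map $(\Delta,g)$ has no zero on $\partial\mathbb D$ and has nonzero degree on $\mathbb D$.

**Step 2: sign changes give points of $K$.** Let $Z_\pm$ be the closures of $\{\pm\Delta>0\}$ in $\mathcal T$, and put $Z=Z_+\cap Z_-$. The sets $Z_\pm$ are nonempty by Step 1, and they cover $\mathcal T$ by (G2).

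Let $z\in Z$. Take a small flow box in $\mathcal T$ around $z$, formed by orbit segments indexed by an arc. The segments on which $\Delta$ takes a positive value form a nonempty open subset of the arc. The same is true for negative values. By (G2) these two subsets cover the arc, so they intersect. Lemma 4 then gives a point of the flow box whose image under $S$ lies in $K$. Shrinking the box, we obtain $S(z)\in K$. Hence $S(Z)\subset K$.

**Step 3: a connected set of sign changes.** Put
$$\tilde\Delta=\operatorname{dist}(\cdot,Z_-)-\operatorname{dist}(\cdot,Z_+).$$
This function vanishes exactly on $Z$, and it has the sign of $\Delta$ wherever $\Delta\neq0$. By linear homotopy, $(\tilde\Delta,g)$ has nonzero degree on $\mathbb D$.

We claim that some component of $Z\cap\mathbb D$ meets both of the disjoint compact sets
$$Z\cap\partial\mathbb D\cap\{g>0\}\qquad\text{and}\qquad Z\cap\mathbb D\cap\{g\le0\}.$$
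The first is compact because $g\ne0$ on $Z\cap\partial\mathbb D$. Suppose the claim fails. Components and quasi-components coincide in a compact metric space, so $Z\cap\mathbb D$ splits into disjoint compact sets $Z_1,Z_2$ containing these two sets respectively. Then $g>0$ on $Z_1$, and $g<0$ on $Z_2\cap\partial\mathbb D$.

Subtract from $g$ increasing multiples of a nonnegative continuous function equal to $0$ on $Z_1$ and $1$ on $Z_2$. This creates no zero of $(\tilde\Delta,g)$ on $\partial\mathbb D$, and eventually removes all its zeros. That contradicts the nonzero degree, and proves the claim.

On the component just found, $g$ takes a positive value and the value zero. Lift $t$ to a real function on $\mathbb D$. The image of the component under $z\mapsto\varphi^{-t(z)}S(z)$ is the required set. ∎

**Proposition 6.** *Under (G1) and (G2), $H$ has an orbit in $\mathcal N$ going from $\{I<I_1\}$ to $\{I>I_2\}$.*

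*Proof.* Suppose that $K\subset\{I\le I_2\}$. Let $K_b$ be the component of $K\cap\Lambda_0$ containing $\Lambda_0\cap\{I\le I_1\}$. Let $U$ be the component of $\Lambda_0\setminus K_b$ containing the upper boundary. Both sets are invariant under $\varphi^1$. Since $K_b$ is compact and connected, $U$ is a half-open annulus.

Apply Birkhoff's theorem to $\Phi$ and $\varphi^tU$ in each slice. The frontier of $U$ then sweeps out a barrier $\mathcal T\subset K$, contained in $\{I_1\le I\le I_2\}$, and $U$ is the whole region of $\Lambda_0$ above it. The connected set of Lemma 5 meets $\mathcal T\cap\Lambda_0\subset K_b$, so it lies in $K_b$. It also meets $U$, which is a contradiction.

So $K^\circ$ meets $\{I>I_2\}$, and it contains a recurrent point there. An orbit in $O$ asymptotic to the orbit of that point enters $\{I>I_2\}$. A subsegment of this orbit goes from $\{I<I_1\}$ to $\{I>I_2\}$ within $\{I_1-\varepsilon<I<I_2+\varepsilon\}$, where $\widehat H=H$. ∎

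## 6. Genericity, and proof of Theorem B

Having an orbit as in Proposition 6 is an open property of $G$. It remains to show that (G1) and (G2) hold on a residual subset of $\mathcal U\cap C^k$. There are finitely many windows, so we fix one.

Split (G1) into its $t$-part and its $\vartheta$-part. Split (G2) into the conditions for segments of duration $1/j$, $j\ge1$. Each of these countably many conditions is open. Indeed, barriers and orbit segments have convergent subsequences as $G$ converges, and $\Delta$ and $P_{\mathcal T}$ depend continuously on the data. So the failure of a condition passes to the limit. By Baire's theorem, it suffices to prove that each condition is dense.

Since $\varepsilon$ is fixed, a $C^k$-small change of $G$ makes $H$ smooth and Kupka–Smale. We assume this from now on, as in [BKZ].

### 6.1. Perturbations

**Lemma 7.** *For every sufficiently small smooth function $\psi(t,\vartheta)$ on $\mathbb T^2$, there is a perturbation of $G$, tending to zero in $C^\infty$ with $\psi$, with the following effects.*

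- *The manifold $\Lambda$ and its dynamics are unchanged.*
- *Every $P_{\mathcal T}$ is replaced by $P_{\mathcal T}+\psi$, up to a constant.*
- *If $\psi=\psi(t)$, then $\Delta$ is replaced by $\Delta-\psi'(t)$.*

*Proof.* By (4), the points of $\Sigma$ used in §4.3 lie in a compact subset of the interior of $\{\chi=1\}$. Take a short flow box $\{\varphi^s\zeta:0\le s\le s_0\}$ over a neighbourhood of this compact set in $\Sigma$, contained in $\{\chi=1\}$.

Add a variable $e$ conjugate to $t$, and put $\mathcal H=H+e$. Extend $t,e,\vartheta,I,X,\varepsilon Y$ from the section as first integrals of $\mathcal H$, and denote the extensions by bars. Together with $(s,\mathcal H)$, they form the usual symplectic flow-box coordinates. The functions $s,\bar t,\bar\vartheta$ do not depend on $e$.

Let $\chi_1$ be smooth, supported in $(0,s_0)$, and of integral $1$. Subtract $\chi_1(s)\psi(\bar t,\bar\vartheta)$ from $H$, multiplied by a fixed cutoff equal to $1$ near the relevant flow lines. Along these lines, the new equations keep $\bar t,\bar\vartheta,\bar X,\bar Y$ constant and give $\dot s=1$. Across the box, $\bar I$ increases by $\partial_\vartheta\psi$, $\bar e$ increases by $\partial_t\psi$, and $\mathcal H$ returns to its initial value. The new orbit of $\zeta\in\Sigma$ therefore leaves the box on the old orbit of $\Psi(\zeta)$, where
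$$\Psi:(I,E)\mapsto(I+\partial_\vartheta\psi,\ E-\partial_t\psi)$$
and the other coordinates are fixed.

By (R), the perturbation does not affect $\Lambda$, the past of $\mathcal W^-$, or the future of $\mathcal W^+$ beyond the box. Hence $\mathcal W^-$ and $\pi^-$ are unchanged, while $\mathcal W^+$ and $\pi^+$ become $\Psi^{-1}\mathcal W^+$ and $\pi^+\circ\Psi$. Substituting in the definitions of $v_0$ and $\Delta$ gives the result. ∎

### 6.2. Density of (G2)

Fix $j$ and put $t_i=i/(4j)\in\mathbb T$. Choose $\psi(t)$ depending linearly on freely prescribed values $a_i=\psi'(t_i)$. A segment of duration $1/j$ contains three consecutive times $t_i$. If the perturbed $\Delta$ vanishes on such a segment, then for some $i$ and some $z\in\Lambda_{t_i}$,
$$(a_i,a_{i+1},a_{i+2})=\big(\Delta(z),\ \Delta(\varphi^{1/(4j)}z),\ \Delta(\varphi^{2/(4j)}z)\big).$$
The right side ranges over a Lipschitz image of a subset of a surface, which has measure zero in $\mathbb R^3$. So almost every small choice of $(a_i)$ gives the required condition.

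### 6.3. Density of (G1)

*Every barrier over the window has irrational rotation number.* Otherwise its slice at $t=0$ contains periodic points. At such a point, the derivative of the return map preserves the convex cone spanned by the right-pointing limit secants of the Lipschitz graph. It therefore has a positive eigenvalue.

By area preservation and the Kupka–Smale property, the point is hyperbolic in $\Lambda_0$, and hence in phase space. So the circle has finitely many periodic points. The arcs between them lie in intersections of stable and unstable manifolds, which contradicts transversality.

*Distinct barriers over the window are disjoint.* Otherwise their slices meet in a nonempty, proper, closed invariant subset of a circle with irrational rotation number. A complementary arc has pairwise disjoint iterates. So does the region between the two graphs over that arc, which contradicts area preservation.

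Put $\bar\gamma=\int\gamma(0,\theta)\,d\theta$. Since the graphs are ordered and uniformly Lipschitz, two barriers satisfy
$$\|\gamma-\gamma'\|_\infty\le C|\bar\gamma-\bar\gamma'|^{1/2}.$$
Here constants may depend on $\varepsilon$. The map $v_0$ is obtained from $\gamma$ by uniform contractions with Lipschitz data. Therefore
$$\|P_{\mathcal T}-P_{\mathcal T'}\|_\infty\le C\|\gamma-\gamma'\|_\infty\le C'|\bar\gamma-\bar\gamma'|^{1/2}.\tag{5}$$

Fix four distinct times $t_0,\dots,t_3$, and put $M_i(\mathcal T)=\max_\vartheta P_{\mathcal T}(t_i,\vartheta)$. Choose $\psi(t)$ depending linearly on $a\in\mathbb R^3$, with $\psi(t_0)=0$ and $\psi(t_i)=a_i$ for $i=1,2,3$. If the maximum set of $P_{\mathcal T}+\psi$ meets all four circles $\{t=t_i\}$, then
$$a=\big(M_0(\mathcal T)-M_i(\mathcal T)\big)_{i=1,2,3}.$$
By (5), as $\mathcal T$ varies these vectors form a $\frac12$-Hölder image of a subset of $\mathbb R$. This image has Hausdorff dimension at most $2$, so it has measure zero in $\mathbb R^3$. Thus almost every small $a$ gives the $t$-part of (G1) for all barriers at once. The same argument with $\psi=\psi(\vartheta)$ gives the $\vartheta$-part.

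This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

We show that a dense set of $G_0$ satisfies the hypotheses of Theorem B at some resonance.

**Choice of the resonance.** At an interior point where $\partial^2h$ is invertible, the expression
$$(\partial h-\varrho)\cdot(\partial^2h)^{-1}(\partial h-\varrho)$$
is a nonzero polynomial in $\varrho$. So it is nonzero for some $\varrho\in\mathbb Z^n$. The change of variables $q\mapsto q-t\varrho$ preserves periodicity and replaces $h$ by $h-\varrho\cdot p$. We may therefore assume that, on some open set, $\partial h$ is a diffeomorphism and
$$\partial h\cdot(\partial^2h)^{-1}\partial h\ne0.\tag{6}$$

Let $G_1$ be a trigonometric polynomial in $q$, of degree $d$, with coefficients depending on $(t,p)$. Such functions are dense in $C^k$. Choose $p^0$ in the open set above with $\partial h(p^0)=\omega_0\mathsf e$, where $\omega_0$ is irrational, $\mathsf e\in\mathbb Z^n$ is primitive, and $j\cdot\mathsf e\ne0$ for all integer vectors with $0<|j|\le d$. This is possible because rational directions outside finitely many hyperplanes are dense.

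After a change of variables in $GL(n,\mathbb Z)$, we have $\mathsf e=(1,0,\dots,0)$. Take $m=1$ and write $p^0=(I^0,J^0)$. By (6) and Cramer's rule, $B=\partial_J^2h(p^0)$ is invertible. Hence $J_*$ is defined near $I^0$, and
$$\omega'(I^0)=\det\partial^2h(p^0)/\det B\neq0 .$$
By the choice of $\mathsf e$, the average of $G_1$ over $(t,\theta)$ does not depend on $x$.

**Choice of the potential.** Near $x=0$, take real linear coordinates in which $B=\operatorname{diag}(s_1,\dots,s_r)$, with $s_i=\pm1$. Let $W$ be a smooth function on $\mathbb T^r$ which, on a fixed small ball, equals
$$\frac12\sum_is_ix_i^2-\frac{s_1x_1^3}{3c_0}.$$
Take $c_0>0$ much smaller than the radius of the ball. Put $G_0=G_1+\lambda W(x)$, with $\lambda>0$ arbitrarily small. In the ball, the slow system at $I^0$ is
$$x_1''=\lambda(x_1-x_1^2/c_0),\qquad x_i''=\lambda x_i\quad(i\ge2).$$
The origin is hyperbolic. It has a homoclinic loop with $0<x_1\le3c_0/2$ and $x_i=0$ for $i\ge2$. The product structure shows that this loop is nondegenerate.

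Nondegeneracy is transversality within the energy level of the equilibrium, so the loop persists for $I$ in a small interval $\mathcal C$ around $I^0$. Theorem B applies. Since $\omega_0$ is irrational, $\mathcal C_{N,\varepsilon}$ contains a fixed interval around $I^0$ for all small $\varepsilon$.

**Conclusion.** For each $G_0$ in a dense subset of $C^k$, we have found a $C^3$-open neighbourhood $\mathcal U_{G_0}$ and a number $\ell_{G_0}\in(0,1]$ with the following property. For every $\varepsilon<\ell_{G_0}$, a $C^k$-dense set of $G\in\mathcal U_{G_0}\cap C^k$ has an orbit whose action changes by more than $\ell_{G_0}$. Define
$$\ell(G)=\tfrac12\sup_{G_0}\ \min\big\{\ell_{G_0},\ \operatorname{dist}_{C^3}(G,\,C^3\setminus\mathcal U_{G_0})\big\}.$$
This function is Lipschitz for the $C^3$ norm, and it is positive on an open dense subset of $C^k$.

If $\ell(G)>\varepsilon$, there is a $G_0$ such that all $G'$ near $G$ satisfy $G'\in\mathcal U_{G_0}$ and $\varepsilon<\ell(G')<\ell_{G_0}$. So the perturbations $G'$ having an orbit with drift greater than $\ell(G')$ are dense in $\{\ell>\varepsilon\}$. They form an open set, by continuity of $\ell$ and of finite orbit segments. ∎
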